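\documentclass[11pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\kk}{\Bbbk}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\bT}{\mathbb T}
\newcommand{\bV}{\mathbb V}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
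\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fS}{\mathfrak S}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\md}{\text{-}\mathrm{mod}}
\newcommand{\pH}{{}^p\!H}
\newcommand{\asl}{\widehat{\mathfrak{sl}}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Perv}{Perv}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\IC}{IC}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ct}{ct}
\DeclareMathOperator{\res}{res}

\title{Symplectic duality is Ringel duality in affine type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14F08, 14D21, 16G20, 17B67}

\begin{document}

\begin{abstract}
To every quiver variety of affine type $A$ and every field $\kk$ we attach a category of perverse sheaves, and we identify it with the modules over an explicit algebra acting on a Fock space. The category is fully stratified, and its strata are the Hilbert--Schur algebras of Braden and Mautner. We prove that symplectic dual varieties have Ringel dual categories. As applications, we describe all perverse sheaves constructible along the leaves of an Uhlenbeck space of rank at least three, and we express hyperbolic stalks of modular intersection cohomology through irreducible modular representations of affine Lie algebras.
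\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%

Fix a field $\kk$ and integers $n,r\ge1$. For $v,w\in\N^n$ with $\sum w_i=r$, let
\[\pi\colon M(v,w)\to X(v,w)\]
be the map from the smooth to the affine Nakajima variety of the cyclic quiver with $n$ vertices (the Jordan quiver if $n=1$). The target is an Uhlenbeck space of rank $r$ instantons on $\Sigma=\C^2/\Gamma$, where $\Gamma=\Z/n$. Assume that $w-Cv\in\N^n$, where $C$ is the Cartan matrix. Level-rank duality then attaches to $X=X(v,w)$ a variety $X^!=X(v^!,w^!)$ with $n$ and $r$ exchanged, the \emph{symplectic dual} of $X$ \cite{BLPW,NT}. The nilpotent cone of $\mathfrak{gl}_N$ and the symmetric product $S^c(\C^2)$ are self-dual members of this family. The Uhlenbeck space of $SU(r)$-instantons of charge $c$ on $\C^2$ is dual to $S^c(\C^2/(\Z/r))$.

Braden and Mautner have proposed to study modular perverse sheaves on symplectic singularities, with symplectic duality appearing as Ringel duality. The evidence is the following.

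\begin{theorem*}[\cite{Mau,AM,BM19}]
Let $X$ be the nilpotent cone of $\mathfrak{gl}_N$ or a unimodular affine hypertoric variety. The equivariant perverse sheaves on $X$ that are constructible along symplectic leaves form a highest weight category. Its Ringel dual is the corresponding category for $X^!$.
\end{theorem*}

The next case they considered behaves differently. Throughout, $\Perv$ denotes perverse sheaves constructible along symplectic leaves.

\begin{theorem*}[{\cite[Theorems 1.2 and 4.7, Proposition 4.13]{BM22}}]
The category $\Perv(S^m(\C^2),\kk)$ is equivalent to modules over the Hilbert--Schur algebra $HS_\kk(m,m)$. The pushforwards of the shifted constant sheaves on $\prod_i\Hilb^{\rho_i}(\C^2)$, for $\rho\vdash m$, represent hyperbolic stalk functors. Their sum is a projective generator and an injective cogenerator.
\end{theorem*}

This is not a highest weight category in general. We will show that Ringel duality nevertheless holds throughout affine type $A$, and that Hilbert--Schur algebras take the place of the semisimple strata of a highest weight category.

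Let $\cS_v$ be the Springer sheaf $\pi_*\kk[\dim M(v,w)]$. Let $\cH_m$ be the Springer sheaf on $S^m\Sigma$ obtained by taking $v=(m,\dots,m)$ and $w=(1,0,\dots,0)$. Write $\star$ for the external product followed by pushforward along the sum map.

\begin{definition}
Let $\cT$ be the sum of the sheaves $\cS_u\star\cH_{\rho_1}\star\dots\star\cH_{\rho_a}$ on $X$, over all partitions $\rho$ and all $u$ with $w-Cu\in\N^n$ for which this makes sense (see Section~\ref{sec:sum}). Let $\cP(X,\kk)\subset\Perv(X,\kk)$ be the full subcategory of subquotients of finite sums of copies of $\cT$.
\end{definition}

In Section~\ref{sec:fock} we define combinatorially two rings $R$ and $R^!$, free of finite rank over $\Z$, which are exchanged when $X$ is replaced by $X^!$.

\begin{theorem}\label{thm:main}
For every $X$ as above and every field $\kk$, the following hold.
\begin{enumerate}
\item $\cP(X,\kk)\simeq(R\otimes\kk)\md$ and $\End(\cT)\cong R^!\otimes\kk$.
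\item The category $\cP(X,\kk)$ is fully stratified, each stratum is equivalent to $HS_\kk(m,m)\md$ for some $m$, and $\cT$ is a tilting generator.
\item The categories $\cP(X,\kk)$ and $\cP(X^!,\kk)$ are Ringel dual. In particular there is an equivalence
\[R\Hom(\cT,-)\colon D^b\cP(X,\kk)\xrightarrow{\ \sim\ }D^b\cP(X^!,\kk),\]
which takes $\cT$ to a projective generator and takes an injective cogenerator to $\cT^!$.
\end{enumerate}
\end{theorem}

Passing from $\Perv$ to $\cP$ plays the role of equivariance in the earlier cases. Some such restriction is unavoidable: for $X=\Sigma$ with $n\ge3$, the category $\Perv(X,\C)$ has $n+1$ simple objects, while $\Perv(X^!,\C)$ has two. Proposition~\ref{prop:intrinsic} characterizes $\cP(X,\kk)$ without using resolutions. There is no restriction for $S^c(\C^2)$, by the theorem quoted above, nor in the following case.

\begin{theorem}\label{thm:uhl}
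Let $X$ be the Uhlenbeck space of $SU(r)$-instantons of charge $c$ on $\C^2$, with $r\ge3$. Then $\cP(X,\kk)=\Perv(X,\kk)$. Hence $\Perv(X,\kk)$ is equivalent to modules over the endomorphism algebra of the sheaf $\cT^!$ on $S^c(\C^2/(\Z/r))$.
\end{theorem}

The varieties $X$ are also the slices in the double affine Grassmannian of $SL_r$ \cite{BF}. With rational coefficients, their intersection cohomology is related to representations of $\asl_r$ in \cite{N09,N18}; the latter paper leaves positive characteristic open. We obtain the following modular statement.

\begin{theorem}\label{thm:satake}
Let $r\ge2$, and let $L_\kk(w^!)$ be the irreducible module of highest weight $\sum w^!_j\Lambda_j$ over the Kostant form of $\asl_r$ tensored with $\kk$. The hyperbolic stalk of $\IC(X,\kk)$ at the cone point has the same dimension as the weight space of $L_\kk(w^!)$ of weight $\sum w_j^!\Lambda_j-\sum v^!_j\alpha_j$.
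\end{theorem}

Other aspects of symplectic duality have been studied for this family, among them Koszul duality \cite{SVV,BLPW} and Goresky--MacPherson duality \cite{LR}. They do not concern modular perverse sheaves.

\subsection{Structure of proof}
We choose a point on each leaf and let $\Phi$ be the sum of the hyperbolic stalk functors at these points. It is exact and faithful. The proof is a double centralizer argument on $\Phi(\cT)$. A similar strategy is used for hypertoric varieties in \cite{BM19}, and Ringel self-duality of Schur algebras \cite{Don} is the classical model.

\subsubsection{Endomorphisms}
The stable basis of Maulik and Okounkov \cite{MO} identifies $\Phi(\cT)$, over $\Z$, with a lattice $\sF$ built from Fock spaces. The same lattice arises from $X^!$. Since $\Phi$ is faithful modulo every prime, $\End(\cT)$ is saturated in $\End_\Z(\sF)$, so it suffices to compute it over $\Q$. We do this using Nakajima's Hecke correspondences \cite{N98} and a cyclic version of Baranovsky's correspondences \cite{Bar}. The link between stable bases and hyperbolic restriction is due to Nakajima \cite{N17}. Chern classes of the $\Ext$ bundle were used to construct Heisenberg operators by Licata and Savage \cite{LS}.

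\subsubsection{Projective generators}
For formal reasons, $\cP(X,\kk)$ is the module category of a subalgebra of $R\otimes\kk$. We group the leaves into strata that are locally symmetric products of a smooth surface, up to a smooth factor. The results of \cite{BM22}, and a count of Lagrangian components in the manner of \cite{MV}, give a lower bound on the dimension of the subalgebra that is independent of $\kk$. The bound equals $\rk R$. This identifies the algebra and produces its stratification at the same time.

\subsection{Outline of the paper}
Section~\ref{sec:fock} defines $\sF$, $R$ and $R^!$. Section~\ref{sec:perv} describes the stratification and local structure of $X$, and Section~\ref{sec:hyp} introduces $\Phi$. In Section~\ref{sec:hom} we construct morphisms between Springer sheaves and compute their effect on hyperbolic stalks. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}, and Theorems~\ref{thm:uhl} and~\ref{thm:satake} in Section~\ref{sec:apps}.

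%%%%%%%%%%%%%%%%%%%
\section{A Fock space and two algebras}\label{sec:fock}
%%%%%%%%%%%%%%%%%%%

\subsection{Beads on a cylinder}
The cylinder $\Z^2/\Z(n,-r)$, with coordinates $(s,t)$, has $r$ rows and $n$ columns, each a copy of $\Z$. An \emph{ideal} is a nonempty proper subset that is stable under decreasing either coordinate. Fix one ideal. A \emph{configuration} is a subset obtained from it by moving finitely many elements, called beads. Let $\cF$ be the semi-infinite wedge space over $\Z$ spanned by the configurations, with the form making them orthonormal.

For $i\in\Z/n$, let $f_i$ be the operator that moves a bead from $(s,t)$ to $(s+1,t)$, summed over all positions with $s\equiv i$. Let $e_i$ be its adjoint. Define $f_j^!,e_j^!$ for $j\in\Z/r$ in the same way using the second coordinate. These operators give commuting actions of $\asl_n$ and $\asl_r$. When $n=1$ we omit $e_i,f_i$ and put $\asl_1=0$, and likewise when $r=1$. For $k\ge1$, let $B_k$ move a bead from $(s,t)$ to $(s+nk,t)=(s,t+rk)$. The $B_k$ and their adjoints $B_k^*$ generate a Heisenberg algebra commuting with both actions.

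Configurations with given row charges $s_1,\dots,s_r$ correspond to $r$-tuples of partitions $Y=(Y^t)$: row $t$ has beads at $s_t+Y^t_a-a+1$ for $a\ge1$. A box of content $c$ in $Y^t$ has \emph{residue} $s_t+c\in\Z/n$. If wedge factors are ordered row by row, then $f_i$ adds a box of residue $i$ with coefficient $1$. The operator $B_k$ adds a ribbon of length $nk$ with coefficient $(-1)^h$, where $h$ is the number of beads jumped.

\subsection{Weights and level-rank duality}
Write $\alpha_i$ for the standard basis vectors of $\Z^n$ or $\Z^r$, and put $\delta=\sum\alpha_i$. We grade $\cF$ by $(\Z^n\oplus\Z^r)/\Z(\delta,-\delta)$, so that the fixed ideal has degree $0$, and $f_i$ and $f^!_j$ have degrees $(\alpha_i,0)$ and $(0,\alpha_j)$. The graded pieces are written $\cF[u',u'']$.

Let $\Xi$ be the set of triples $\lambda=(\bar\lambda,\lambda',\lambda'')$, where $\bar\lambda$ is a configuration which is an ideal and $(\lambda',\lambda'')\in\Z^n\oplus\Z^r$ lifts its degree. The group $\Z$ acts on $\Xi$ by
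\[\lambda+m=(\bar\lambda,\lambda'+m\delta,\lambda''-m\delta).\]
Let $w(\lambda)_i$ be the number of rows of $\bar\lambda$ with charge congruent to $i$. The vector $\bar\lambda$ generates an irreducible $\asl_n$-module $V_\lambda$ over $\Q$, of highest weight $w(\lambda)$, and an irreducible $\asl_r$-module $V^!_\lambda$. We grade them by $\Z^n$ and $\Z^r$, with the highest vectors in degrees $\lambda'$ and $\lambda''$. Frenkel's level-rank duality \cite{Fre} (see also \cite{Ugl,N09}) states that
\begin{equation}\label{eq:frenkel}
\cF_\Q=\bigoplus_{\nu\in\Xi/\Z}V_\nu\otimes V^!_\nu\otimes\Q[B_1,B_2,\dots].
\end{equation}

\begin{lemma}\label{lem:weights}
Let $\lambda\in\Xi$ and $w=w(\lambda)$.
\begin{enumerate}
\item The space $\cF[\lambda'+v,\lambda'']$ has as a basis the $r$-tuples of partitions with the row charges of $\bar\lambda$ and with $v_i$ boxes of residue $i$.
\item For $\mu\in\Xi$, we have $\mu'-\lambda'\in\N^n$ if and only if $\lambda''-\mu''\in\N^r$. In this case we write $\lambda\le\mu$.
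\item The map $\mu\mapsto v=\mu'-\lambda'$ is a bijection from $\{\mu\ge\lambda\}$ to the set of $v\in\N^n$ with $w-Cv\in\N^n$, and $w(\mu)=w-Cv$.
\end{enumerate}
\end{lemma}

\begin{proof}
A sequence of moves preserves the row charges exactly when its vertical moves have total degree in $\Z\delta$. This gives (1).

If $v$ and $w-Cv$ lie in $\N^n$, then $\cF[\lambda'+v,\lambda'']\ne0$. For $n\ge2$ this holds because every dominant weight below the highest weight occurs in $V_\lambda$ \cite[Proposition 12.5]{Kac}, and for $n=1$ it is clear. The eigenvalue of $[e_i,f_i]$ in degree $(\lambda'+v,*)$ is $(w-Cv)_i$, so $w(\mu)=w-C(\mu'-\lambda')$. Hence the first condition in (2) is equivalent to $\cF[\mu',\lambda'']\ne0$. By symmetry, so is the second.

Injectivity in (3) follows from (1) and (2). For surjectivity, take a configuration in $\cF[\lambda'+v,\lambda'']$ and push the beads down each column until there are no gaps. The result is an ideal, because the differences between adjacent column heights are the numbers $(w-Cv)_i\geq0$.
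\end{proof}

Exchanging the two coordinates interchanges $n$ and $r$. It gives a bijection $\nu\mapsto\nu^t$ between the two sets $\Xi$, which reverses the order and satisfies $(\nu+m)^t=\nu^t-m$. From now on we fix $\lambda\le\mu$ and put
\[w=w(\lambda),\qquad X=X(\mu'-\lambda',w).\]
Every variety considered in the introduction arises in this way, for a suitable choice of the fixed ideal. The dual $X^!$, and any other object marked by~$!$, is defined in the same way from the pair $\mu^t\le\lambda^t$.

\subsection{The bimodule}\label{sec:bimodule}
For a positive integer $p$, let $\le_p$ mean $\le$ if $p\ge2$ and equality if $p=1$. With $\rho,\sigma$ denoting partitions, define finite sets
\[
I=\{(\kappa,\rho):\lambda\le\kappa,\ \kappa+|\rho|\le_n\mu\},\qquad
J=\{(\eta,\sigma):\lambda\le_r\eta,\ \eta+|\sigma|\le\mu\}.
\]

For $(p,q)=(n,1)$, $(1,r)$ or $(1,1)$, let $\Lambda_{p,q}[m]$ be the degree $(m\delta,0)$ part of the Fock space of $\Z^2/\Z(p,-q)$, and let $\Lambda_{p,q}=\bigoplus_m\Lambda_{p,q}[m]$. Thus $\Lambda_{1,r}$ has a basis of $r$-tuples of partitions. The space $\Lambda_{n,1}$ has a basis of partitions with empty $n$-core or, reading by columns, of $n$-tuples of partitions. We have
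\begin{equation}\label{eq:vacuum}
\Lambda_{p,q}\otimes\Q=\Lambda^\circ_{p,q}\otimes\Q[B_1,B_2,\dots],\qquad\Lambda_{p,q}^\circ=\textstyle\bigcap_k\ker B_k^*,
\end{equation}
and $\Lambda^\circ_{1,1}=\Q$.

Let $(\kappa,\rho)\in I$ and $(\eta,\sigma)\in J$, where $\rho$ has $a$ parts and $\sigma$ has $b$ parts. With $1\le i\le a$ and $1\le j\le b$, put
\[
\sF^{\eta,\sigma}_{\kappa,\rho}=\bigoplus\cF\Big[\kappa'-\sum_jm_{0j}\delta,\ \eta''\Big]\otimes\bigotimes_j\Lambda_{1,r}[m_{0j}]\otimes\bigotimes_i\Lambda_{n,1}[m_{i0}]\otimes\bigotimes_{i,j}\Lambda_{1,1}[m_{ij}].
\]
The sum is over nonnegative integers with $m_{i0}+\sum_jm_{ij}=\rho_i$ and $m_{0j}+\sum_im_{ij}=\sigma_j$. Let $\sF$ be the sum of these lattices over $I\times J$.

The tensor factors form an $(a+1)\times(b+1)$ array, with $\cF$ in position $(0,0)$. For each $k$, the copies of $B_k$ acting on them generate $\Sym(\Q^{a+1}\otimes\Q^{b+1})$. For a sequence of partitions $\tau=(\tau_k)_{k\ge1}$, almost all empty, put $|\tau|=\sum k|\tau_k|$ and $\mathbb S_\tau(\Q^{a+1})=\bigotimes_k\mathbb S_{\tau_k}(\Q^{a+1})$, where $\mathbb S$ denotes a Schur functor. This space has gradings $\deg_0,\dots,\deg_a$, in which the $i$th basis vector of the $k$th copy of $\Q^{a+1}$ contributes $k$ to $\deg_i$. Define
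\begin{align*}
U_{\nu,\tau}(\kappa,\rho)&\subset V_\nu\otimes(\Lambda^\circ_{n,1})^{\otimes a}\otimes\mathbb S_\tau(\Q^{a+1}),\\
U^!_{\nu,\tau}(\eta,\sigma)&\subset V^!_{\nu+|\tau|}\otimes(\Lambda^\circ_{1,r})^{\otimes b}\otimes\mathbb S_\tau(\Q^{b+1})
\end{align*}
by the following degree conditions. In the first space, the degree in $V_\nu$ plus $\deg_0\cdot\,\delta$ is $\kappa'$, and the degree in the $i$th copy of $\Lambda^\circ_{n,1}$ plus $\deg_i$ is $\rho_i$. In the second, the corresponding sums are $(\eta+|\sigma|)''$ and $\sigma_j$. Let $U_{\nu,\tau}$ and $U^!_{\nu,\tau}$ be the sums of these spaces over $I$ and $J$ respectively.

\begin{proposition}\label{prop:bimodule}
The decompositions \eqref{eq:frenkel} and \eqref{eq:vacuum} and the Cauchy formula give
\begin{equation}\label{eq:bimodule}
\sF_\Q=\bigoplus_{\nu\in\Xi,\ \tau}U_{\nu,\tau}\otimes U^!_{\nu,\tau}.
\end{equation}
There is an isomorphism of lattices $\sF\cong\sF^!$ which interchanges the two tensor factors in \eqref{eq:bimodule}.
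\end{proposition}

\begin{proof}
Take a homogeneous tensor with components $u\in V_\nu$ and $u^!\in V_\nu^!$. There is a unique representative $\nu$ of its $\Z$-orbit for which $u$ satisfies the first condition defining $U_{\nu,\tau}$. Let $d^\circ$ be the total degree in $(\Lambda^\circ_{1,r})^{\otimes b}$. The condition on the degree in $\cF$ then reads $\deg u^!=\eta''-d^\circ\delta$. Since $d^\circ=|\sigma|-|\tau|+\deg_0$, with $\deg_0$ computed in $\mathbb S_\tau(\Q^{b+1})$, this is the first condition defining $U^!_{\nu,\tau}$. This proves \eqref{eq:bimodule}.

The maps $(\eta,\sigma)\mapsto((\eta+|\sigma|)^t,\sigma)$ and $(\kappa,\rho)\mapsto((\kappa+|\rho|)^t,\rho)$ are bijections $J\to I^!$ and $I\to J^!$. Transpose the array and each cylinder. The degrees of the corner factors agree, because $|\rho|-\sum_im_{i0}=|\sigma|-\sum_jm_{0j}$. The resulting isomorphism preserves every $B_k$ and exchanges the two affine Lie algebras, so it exchanges the tensor factors.
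\end{proof}

\begin{definition}
Inside $\End(\sF_\Q)$, put
\[R=\End_\Z(\sF)\cap\prod_{\nu,\tau}1\otimes\End(U^!_{\nu,\tau}),\qquad R^!=\End_\Z(\sF)\cap\prod_{\nu,\tau}\End(U_{\nu,\tau})\otimes1.\]
\end{definition}

Each of these rings is the centralizer of the other in $\End_\Z(\sF)$. By Proposition~\ref{prop:bimodule}, $R^!$ is the ring $R$ of the dual pair.

\begin{example}
Let $n=1$, $r\ge2$ and $\mu=\lambda+1$. Then $X$ is the product of $\C^2$ and the minimal nilpotent orbit closure of $\mathfrak{sl}_r$, and $X^!=\C^2/(\Z/r)$. The part of $\sF$ indexed by $(\lambda,\varnothing)\in J$ is $\Z^r\oplus\Z$. The corresponding corner of $R$ consists of the pairs $(g,c)$, where $g$ is an integer matrix all of whose rows and columns sum to $c$. It has rank $(r-1)^2+1$, as does the endomorphism ring of the Springer sheaf of $X^!$.
\end{example}

%%%%%%%%%%%%%%%%%%%
\section{Perverse sheaves on cyclic quiver varieties}\label{sec:perv}
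%%%%%%%%%%%%%%%%%%%

Following \cite{CB1}, adjoin to the cyclic quiver a vertex $\infty$ joined to the vertex $i$ by $w_i$ arrows. A \emph{module} is a finite-dimensional module over the preprojective algebra of this quiver. It is \emph{framed} or \emph{unframed} if its dimension at $\infty$ is $1$ or $0$. A framed module is \emph{stable} if it is generated at $\infty$. For $v\in\N^n$, the varieties $M(v,w)$ and $X(v,w)$ parametrize stable and semisimple framed modules of dimension $v$, and $\pi$ is semisimplification. The variety $M(v,w)$ is smooth, symplectic, and connected or empty, and $\pi$ is projective and semismall onto its image \cite{N98,CB1}. We write $M_1(m,r)$ for the variety with $n=1$, which is the Gieseker space of framed rank $r$ sheaves.

\subsection{Stratification}
Semisimple unframed modules of dimension $m\delta$ are parametrized by $S^m\Sigma$. Put $\Sigma^\circ=\Sigma\smallsetminus0$ if $n\ge2$ and $\Sigma^\circ=\C^2$ if $n=1$. The unframed simple modules are the modules $S_p$ of dimension $\delta$, for $p\in\Sigma^\circ$, together with the vertex simples if $n\ge2$. The locus of simple modules in $X(v,w)$ is nonempty exactly when $v=\nu'-\lambda'$ with $\lambda\le_r\nu$ \cite[Theorems 1.2 and 8.1]{CB1}. We then denote it by $X_\nu^\reg$. The map $\pi$ is an isomorphism over it.

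Hence $X$ is the disjoint union of the \emph{strata}
\[Z_{\nu,m}=X^\reg_\nu\times S^m\Sigma^\circ,\qquad\lambda\le_r\nu,\quad\nu+m\le_n\mu.\]
The \emph{leaves} are obtained by further fixing the partition $\rho\vdash m$ of multiplicities of the points of $\Sigma^\circ$. If $\rho$ has $m_k$ parts equal to $k$, then ordering the points gives a Galois cover of the leaf $(\nu,\rho)$ with group $\prod_k\fS_{m_k}$.

The closure of $Z_{\nu,m}$ is contained in the union of the $Z_{\nu_1,m_1}$ with $\nu_1\le\nu$ and $\nu_1+m_1\le\nu+m$. We order the strata by these two inequalities. The map
\begin{equation}\label{eq:dualstrata}
(\nu,m)\mapsto((\nu+m)^t,m)
\end{equation}
is an order-reversing bijection from the strata of $X$ to those of $X^!$.

\subsection{Local structure}
We need a functorial form of the slice theorem of \cite[\S3.2]{N01} and \cite[\S4]{CB2}.

\begin{lemma}\label{lem:slice}
Fix finitely many non-isomorphic simple modules, and let $\widehat Q$ be their $\Ext^1$-quiver, which is a double quiver. Consider modules over its preprojective algebra that have bounded dimension and semisimplification sufficiently close to $0$. There is an exact fully faithful functor $s$ from these to modules. It sends the vertex simples to the given simples and induces bijections on submodules. In each dimension vector it identifies saturated analytic neighborhoods in the two moduli stacks.

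The same holds for deformed preprojective algebras, in families: adding $t\zeta$ to the parameter adds $t\,\zeta\cdot\dim S$ to the parameter at the vertex $S$ of $\widehat Q$. It also holds equivariantly for a torus that preserves the symplectic form and the given simples.
\end{lemma}

\begin{proof}
For modules $S,S'$, the linearized gauge action and moment map form a three-term complex with cohomology $\Hom(S,S')$, $\Ext^1(S,S')$ and $\Hom(S',S)^*$. Split these complexes for all pairs of the given simples, invariantly if a torus acts. Let $x$ be any sum of the given simples, with stabilizer $H$ in the gauge group $G$. The representation space then splits as $\mathfrak g x\oplus E\oplus L$, where $E$ is the representation space of $\widehat Q$. We choose the splittings so that $L$ is isotropic and orthogonal to $E$.

The $\mathfrak h$-component of the moment map at $x+e+l$ is then the moment map of $\widehat Q$ at $e$. The remaining components can be solved uniquely for a small $l=l(e,t)$. Solving by iteration expresses $l(e,t)$ as a convergent series in $t$ and in composites of the arrows of $e$, with coefficients independent of $x$. Thus $s(e)=x+e+l(e,t)$ is an exact functor. By Luna's slice theorem it identifies saturated neighborhoods in the two stacks. In particular it preserves simplicity and automorphism groups. Applying this to direct sums shows that it is fully faithful. An exact fully faithful functor that preserves simplicity is bijective on submodules, by induction on length.
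\end{proof}

Write a point $x\in X(v,w)$ as
\begin{equation}\label{eq:point}
x=y_0\oplus0_u\oplus S_{p_1}^{m_1}\oplus\dots\oplus S_{p_b}^{m_b}.
\end{equation}
Here $y_0\in X^\reg_\eta$, the $p_j\in\Sigma\smallsetminus0$ are distinct, and $0_u$ is the unframed module of dimension $u$ with all arrows zero. The Euler form determines the $\Ext^1$-quiver. It consists of the vertex $y_0$ with some loops, a cyclic quiver framed by $w(\eta)$, and a Jordan quiver framed by $r$ for each $p_j$. So near $x$ the map $\pi$ is identified with the semisimplification map of
\begin{equation}\label{eq:chart}
\bV\times M(u,w(\eta))\times\prod_jM_1(m_j,r),\qquad\bV=\Ext^1(y_0,y_0).
\end{equation}
We call this identification a \emph{chart}. One functor $s$ gives charts for all $u$ and $m_j$ in a bounded range, compatibly with direct sums and surjections. When several framings occur together, we use the same splittings for the unframed simples.

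\subsection{Sum maps and Springer sheaves}\label{sec:sum}
The direct sum maps
\[X(v,w)\times S^m\Sigma\to X(v+m\delta,w),\qquad S^m\Sigma\times S^{m'}\Sigma\to S^{m+m'}\Sigma\]
are finite. Over a field they therefore define exact operations $\star$ on perverse sheaves. If $n\ge2$, adding vertex simples embeds $X(v,w)$ in $X(v+u,w)$ as a closed union of leaves, and we omit this embedding from the notation. Put $\cH_\rho=\cH_{\rho_1}\star\dots\star\cH_{\rho_a}$. The precise definition of $\cT$ is
\[\cT=\bigoplus_{(\kappa,\rho)\in I}\cT_{\kappa,\rho},\qquad\cT_{\kappa,\rho}=\cS_{\kappa'-\lambda'}\star\cH_\rho.\]
The same formula defines $\cT_\Z$ over $\Z$. Each summand is self-dual, being the pushforward of a shifted constant sheaf along a proper semismall map from a smooth variety. Morphisms between two such pushforwards, from varieties of dimensions $d$ and $d'$, are cycles of dimension $(d+d')/2$ in the fiber product, and they compose by convolution \cite[\S8.6]{CG}. In particular
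\begin{equation}\label{eq:basechange}
\End(\cT_\kk)=\End(\cT_\Z)\otimes\kk.
\end{equation}

%%%%%%%%%%%%%%%%%%%
\section{The Springer sheaves and hyperbolic restriction}\label{sec:hyp}
%%%%%%%%%%%%%%%%%%%

\subsection{Hyperbolic restriction functors}
The torus $\bT=(\C^*)^r\times\C^*$ acts symplectically on $M(v,w)$. The first factor acts on the framing with characters $z_1,\dots,z_r$. The second scales the two directions of the cyclic quiver by $q$ and $q^{-1}$. The fixed points are the $r$-tuples of partitions $Y$ of Lemma~\ref{lem:weights}(1). At $Y$ the tautological bundles have characters
\[W=\sum_tz_t,\qquad V=\sum_tz_t\sum_{\square\in Y^t}q^{\operatorname{content}(\square)}.\]
The grading by residues comes from an embedding $\Gamma\subset\bT$.

Given a chart at $x$, let one such torus act on each quiver variety in \eqref{eq:chart}, and let $\C^*$ act symplectically on $\bV$ with weights $\pm1$. Choose a generic cocharacter of the product. Let $g\colon X_x^+\hookrightarrow X(v,w)$ be the germ at $x$ of its attracting set, and put
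\[\Phi_x(\cN)=H^0(g^!\cN)_x.\]
Leaves are conical in a chart, so we may compute on the whole cone rather than on a small neighborhood. The choices made for $x$ induce choices for every direct summand of $x$, framed or not. Base change and the K\"unneth formula give, over a field or for Springer sheaves over $\Z$,
\begin{equation}\label{eq:monoidal}
\Phi_x(\cN_1\star\cN_2)=\bigoplus_{x=x_1\oplus x_2}\Phi_{x_1}(\cN_1)\otimes\Phi_{x_2}(\cN_2).
\end{equation}

\begin{proposition}\label{prop:exact}
Take coefficients in $\Z$ or in a field.
\begin{enumerate}
\item The functor $\cN\mapsto(g^!\cN)_x$ is $t$-exact. A sum of functors $\Phi_x$, with at least one $x$ in each leaf, is faithful on perverse sheaves.
\item Let $\cN$ be a Springer sheaf or a sheaf $\cT_{\kappa,\rho}$, pushed forward along $\pi$ from a smooth variety of dimension $d$. Let $j\colon Z\hookrightarrow X(v,w)$ be a locally closed union of leaves. Then $\Phi_x(\pH^0j_*j^!\cN)$ is free on those components of the Lagrangian $\pi^{-1}(X_x^+)$ whose generic point lies over $Z$.
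\end{enumerate}
\end{proposition}

\begin{proof}
In a chart, the closure of a leaf is the image of a product of smooth quiver varieties and symplectic vector spaces, under a proper, equivariant, generically finite map. This product has finitely many fixed points, so its attracting and repelling sets are Lagrangian. It follows that the origin is the only fixed point of the cone, and that the attracting and repelling sets meet each leaf in at most half its dimension. These estimates and Braden's theorem \cite{Bra} give $t$-exactness, as in \cite[Theorem 3.5]{MV} and \cite[Proposition 4.3]{BM22}. If the leaf of $x$ is open in the support of $\cN$, then $\Phi_x(\cN)$ is a fiber of the local system on that leaf. So a nonzero perverse sheaf has a nonzero hyperbolic stalk, which proves faithfulness.

By $t$-exactness and base change, the group in (2) is the top Borel--Moore homology group $H^{BM}_d(\pi^{-1}(X^+_x\cap Z))$.
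\end{proof}

Braden's theorem also shows that Verdier duality exchanges $\Phi_x$ with the dual of the functor defined by the opposite cocharacter.

\subsection{The fixed point basis}
Let $d=\dim M(v,w)$. The tangent space at $Y$ has character $T_Y^{1/2}+(T_Y^{1/2})^*$, where
\[T^{1/2}_Y=\big(W^*V+(q-1)V^*V\big)^\Gamma.\]
Let $\beta(Y)$ be the number of boxes of content $\le0$. In localized $\bT$-equivariant cohomology, put
\[|Y\rangle=(-1)^{\beta(Y)}\,[Y]/e(T_Y^{1/2}),\]
where $e$ is the Euler class. These classes are orthogonal for the intersection form, and each has square $(-1)^{d/2}$.

\begin{lemma}\label{lem:stable}
Taking equivariant fundamental classes identifies the hyperbolic stalk of $\cS_v$ at the origin, over $\Z$, with $\bigoplus_Y\Z|Y\rangle$. Morphisms given by cycles act by equivariant convolution, and transposed cycles act by adjoint operators.
\end{lemma}

\begin{proof}
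By \cite[Theorem 3.3.4, Proposition 3.5.1]{MO}, the stable envelope of $Y$ is an integral Lagrangian cycle. Up to sign, it is the closure of the attracting cell of $Y$ plus a combination of lower cells. Hence the stable envelopes form a $\Z$-basis of the hyperbolic stalk. Because $\bT$ preserves the symplectic form, the envelope of $Y$ restricts to $\pm e(T^{1/2}_Y)$ at $Y$ and to zero at the other fixed points. So it equals $\pm|Y\rangle$. The remaining assertions follow from \cite[\S8.6]{CG}, since all the cycles involved are $\bT$-invariant.
\end{proof}

Apply the lemma to each factor of \eqref{eq:chart}. For $x$ as in \eqref{eq:point} we obtain
\begin{equation}\label{eq:stalkS}
\Phi_x(\cS_v)=\cF[\eta'+u,\eta'']\otimes\bigotimes_j\Lambda_{1,r}[m_j].
\end{equation}
For $\cH_m$ we have $u=m_0\delta$, and the formula becomes $\Lambda_{n,1}[m_0]\otimes\bigotimes_j\Lambda_{1,1}[m_j]$.

For each $(\eta,\sigma)\in J$, fix a point $x_{\eta,\sigma}\in X$ of the form \eqref{eq:point} with $m_j=\sigma_j$, along with a chart and a cocharacter. These points meet every leaf. Let $\Phi$ be the sum of the corresponding functors. Then \eqref{eq:monoidal} and \eqref{eq:stalkS} give
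\begin{equation}\label{eq:PhiT}
\Phi_{x_{\eta,\sigma}}(\cT_{\kappa,\rho})=\sF^{\eta,\sigma}_{\kappa,\rho},\qquad\Phi(\cT_\Z)=\sF,\qquad\Phi(\cT_\kk)=\sF\otimes\kk.
\end{equation}

%%%%%%%%%%%%%%%%%%%
\section{Defining the homomorphisms}\label{sec:hom}
%%%%%%%%%%%%%%%%%%%

In this section the coefficients are $\Q$. We realize $e_i$, $f_i$ and $B_k$ by morphisms of sheaves.

\subsection{A localization formula}
Let $M=M(v,w)$ and $M'=M(v',w)$ have dimensions $d$ and $d'$. The $\Ext$ bundle $\sE$ on $M\times M'$ has rank $(d+d')/2$ and class
\[\sE=\big(W^*V+V'^*W+(q+q^{-1}-2)V'^*V\big)^\Gamma.\]
At a pair $(y,y')$ its class is $2-\chi(y',y)$, where $\chi$ is the Euler characteristic of the three-term complex in the proof of Lemma~\ref{lem:slice}. Put
\[\theta=c_{\rk\sE-1}(\sE),\qquad\epsilon=c_1(q).\]
For $\Gamma$-modules $V,N$ of dimensions $v,\alpha$, put $\langle v,\alpha\rangle=\rk((q-1)N^*V)^\Gamma$. This bilinear form vanishes if either argument is a multiple of $\delta$.

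\begin{lemma}\label{lem:ext}
The multiplicity of the zero weight in $\sE|_{(Y,Y')}$ is the number of beads of $Y'$ that are not beads of $Y$. In the basis $|Y\rangle$, convolution with $\theta$ is
\[(-1)^{\langle v',\alpha_i\rangle}f_i\quad\text{if $n\ge2$ and $v'=v+\alpha_i$},\qquad\frac{(-1)^{k-1}}{nk\epsilon}B_k\quad\text{if }v'=v+k\delta.\]
\end{lemma}

\begin{proof}
Write $\ct$ for the multiplicity of the zero weight. Terms involving two different $z_t$ do not contribute to it, so for the first claim we may assume $W=1$. Then $\ct\sE$ is symmetric in $V,V'$ and vanishes when $V=V'$. It therefore equals $\frac12\ct(D^*D)$, where $D=(q-1)(V'-V)$. Since $D$ is the difference of the generating functions of the two sets of beads, the first claim follows.

Thus $\theta$ vanishes at $(Y,Y')$ unless a single bead has moved, say from $s_t+c$ to $s_t+c+\ell$ in row $t$, where $\ell=1$ or $\ell=nk$. In that case $\theta=e(\sE-1)$, and $N=V'-V$ equals $z_t(q^c+\dots+q^{c+\ell-1})$. Put
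\[K=T_Y^{1/2}+\big(W^*N+(q-1)V^*N\big)^\Gamma.\]
Expanding the definitions gives
\begin{align*}
T_{Y'}^{1/2}&=K+\big((q-1)N^*V'\big)^\Gamma,\\
\sE-T_Y^{1/2}-T_{Y'}^{1/2}&=K^*-K-\big((q-1)N^*N\big)^\Gamma.
\end{align*}
The term $-((q-1)N^*N)^\Gamma$ equals $1$ in the first case of the lemma, and equals $1-q^{nk}+\sum_{a=1}^{k-1}(q^{-na}-q^{na})$ in the second. Hence
\[\frac{e(\sE-1)}{e(T_Y^{1/2})\,e(T_{Y'}^{1/2})}=(-1)^{\rk K-\ct K}\gamma,\qquad\text{where }\gamma=1\text{ or }\gamma=\frac{(-1)^{k-1}}{nk\epsilon}.\]

The coefficient of $z_tq^a$ in $W+(q^{-1}-1)V$ is $1_{a\le0}$, minus $1$ if $Y$ has a bead at $s_t+a+1$ in row $t$. Summing over $c\le a<c+\ell$ gives $\ct K=\beta(Y')-\beta(Y)-h$, where $h$ is the number of beads jumped. The localization formula contributes one more sign, $e(T_{Y'}^{1/2})^2/e(T_{Y'}M')=(-1)^{d'/2}$. Finally, $d'/2-\rk K=\langle v',v'-v\rangle$. So the coefficient of $|Y'\rangle$ in $\theta|Y\rangle$ is $(-1)^{\langle v',v'-v\rangle+h}\gamma$.
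\end{proof}

For $v'=v+\alpha_i$, the Hecke correspondence consists of the pairs $(y,y')$ admitting a surjection $y'\to y$. It is smooth, with normal bundle of class $\sE-1$; see \cite[\S5]{N98}, and \cite[\S3]{SV} for $n=1$. Its equivariant class is therefore $\theta$.

\subsection{Baranovsky correspondences}
Let $v'=v+k\delta$. Consider the pairs $(y,y')$ admitting a surjection $y'\to y$ whose kernel has semisimplification $S_p^k$ for some $p\in\Sigma^\circ$. For $n=1$ this is Baranovsky's correspondence, which has dimension $(d+d')/2+1$ \cite{Bar}. For general $n$, the chart at $\pi(y')$ identifies it near $(y,y')$ with the product of Baranovsky's correspondence and a diagonal, so the same dimension formula holds. Let $\fB_k$ be the sum of the closures of its top-dimensional components.

\begin{proposition}\label{prop:bar}
In $\bT$-equivariant cohomology, $[\fB_k]=\pm k\theta$, with a sign depending only on $k$ and $r$.
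\end{proposition}

\begin{proof}
First let $n=1$. If $r=1$, the classes $|Y\rangle$ correspond up to sign to Schur functions, and $\epsilon[\fB_k]$ acts up to sign as multiplication by the $k$th power sum \cite{Vas}. For general $r$, stable envelopes identify the cohomology with the $r$th tensor power of the rank one cohomology, and Baranovsky's operator with the sum of the $r$ rank one operators \cite[Theorem 12.2.1]{MO}. So in some basis $\varsigma(Y)|Y\rangle$, with $\varsigma(Y)=\pm1$, each $\epsilon[\fB_k]$ acts as $\pm B_k$. Now $\fB_1$ is the Hecke correspondence, so $\epsilon[\fB_1]$ acts as $B_1$ in the basis $|Y\rangle$. This forces $\varsigma(Y)=\pm(\pm1)^{|Y|}$. Hence $\epsilon[\fB_k]$ acts as $\pm B_k$ in the basis $|Y\rangle$ as well, and Lemma~\ref{lem:ext} gives the claim.

For $n\ge2$ we reduce to this case by deformation. Choose $\zeta\in\C^n$ generic subject to $\zeta\cdot\delta=0$. Deforming the moment map equations by $t\zeta$ gives smooth families $M_t,M'_t$ with fiberwise $\bT$-action. The fixed points extend to sections, along which restrictions of equivariant classes are constant. For $t\ne0$ every unframed simple module has dimension $\delta$ \cite[Theorem 1.2]{CB1}, and we define $\fB_{k,t}$ as before.

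The cycles $\fB_{k,t}$ specialize to $\fB_k$. Indeed, the specialization is supported on pairs with $\pi(y')=\pi(y)\oplus kp$ for some $p\in\Sigma$. The locus where $p=0$ has dimension at most $(d+d')/2$ by semismallness, so it contains no component. Near a pair with $p\ne0$, apply Lemma~\ref{lem:slice} in families. The parameter at the vertex $S_p$ is $t\zeta\cdot\delta=0$. So the family $\fB_{k,t}$ is there the product of a constant Baranovsky correspondence and the diagonal of a smooth family.

It remains to compare $[\fB_{k,t}]$ and $\theta$ at a fixed pair $(y,y')$ with $t\ne0$. A nonzero map between stable modules is surjective. So if $y'$ does not surject onto $y$, then $\sE=2+\Ext^1(y',y)$ has two zero weights, and both classes vanish. Otherwise, take a $\bT$-equivariant chart at $\pi(y')$. It identifies the two varieties locally with
\[\bV\times\prod_jM_1(m_j,r)\quad\text{and}\quad\bV\times\prod_jM_1(m_j+k_j,r),\qquad\sum k_j=k.\]
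Additivity of $\chi$ gives $\sE=\bV+\sum_j\sE_j$, where $\sE_j$ is the $\Ext$ bundle of the $j$th factor. By Lemma~\ref{lem:ext}, $e(\sE_j)$ is zero if $k_j>0$, and is the class of the diagonal if $k_j=0$. So $\theta$ vanishes unless exactly one $k_j$ is nonzero. In that case it is the product of the class $\theta$ of that factor with diagonals. The cycle $\fB_{k,t}$ has the same description, so the case $n=1$ applies.
\end{proof}

\subsection{Morphisms of Springer sheaves}
Let $\cD_k$ be the pushforward of $\Q_\Sigma[2]$ along the diagonal $\Sigma\to S^k\Sigma$. Since $\Sigma$ is a rational homology manifold, $\cD_k$ is a simple self-dual perverse sheaf, and the convolution formalism applies to it. Put $p_0=0$. For $0\le j\le b$, the space $\Phi_{kp_j}(\cD_k)$ is a line, spanned by the class of the attracting curve. That class is a nonzero rational multiple of $\epsilon$, where $\epsilon$ is the equivariant parameter of the corresponding factor of the chart. We use the basis vector $\xi_{k,0}=(-1)^{k-1}n\epsilon$, and $\xi_{k,j}=(-1)^{k-1}\epsilon$ for $j\ge1$. These vectors do not depend on any framing.

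\begin{proposition}\label{prop:morphisms}
There are morphisms
\[f_i\colon\cS_v\rightleftarrows\cS_{v+\alpha_i}\colon e_i\quad(n\ge2),\qquad b_k\colon\cS_v\star\cD_k\rightleftarrows\cS_{v+k\delta}\colon b_k^*\]
with the following properties in every chart, once the identification \eqref{eq:stalkS} is multiplied by $(-1)^{\langle\eta'-\lambda',u\rangle}$. Let $B_k^{(j)}$ denote $B_k$ acting on the $j$th factor of \eqref{eq:stalkS}, with $\cF$ as the $0$th factor.
\begin{enumerate}
\item $\Phi_x(e_i)$ and $\Phi_x(f_i)$ are the operators $e_i$ and $f_i$ on $\cF$.
\item $\Phi_x(b_k)$ sends $\phi\otimes\xi_{k,j}$ to $B_k^{(j)}\phi$.
\item The components of $\Phi_x(b_k^*)$ are nonzero multiples of the $B_k^{(j)*}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $f_i$ be the Hecke correspondence multiplied by $(-1)^{\langle v+\alpha_i,\alpha_i\rangle}$. By Lemma~\ref{lem:slice}, in a chart the Hecke correspondence is that of the cyclic factor times a diagonal. We have $v\equiv\eta'-\lambda'+u$ modulo $\delta$. So by Lemma~\ref{lem:ext} our morphism acts by $(-1)^{\langle\eta'-\lambda',\alpha_i\rangle}f_i$, and the stated change of sign removes the scalar. Let $e_i$ be the transposed cycle multiplied by $(-1)^{(d'-d)/2}$. It acts by the adjoint of $f_i$ for the form on $\cF$.

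The cycle $\fB_k$ lifts to a top-dimensional cycle in the fiber product of $M\times\Sigma$ and $M'$. Multiplied by the sign in Proposition~\ref{prop:bar}, it defines $b_k$, and its transpose defines $b_k^*$. In a chart, a simple module of dimension $\delta$ belongs to exactly one of the quiver varieties in \eqref{eq:chart}. So $\fB_k$ is the sum over $0\le j\le b$ of the correspondence of the $j$th factor times diagonals. All these factors have framings of the same rank $r$, so the same sign occurs for each. Now (2) and (3) follow from Proposition~\ref{prop:bar} and Lemmas~\ref{lem:ext} and~\ref{lem:stable}.
\end{proof}

From now on \eqref{eq:stalkS} and \eqref{eq:PhiT} include these signs. The proposition applies in particular to the sheaves $\cH_m$.

%%%%%%%%%%%%%%%%%%%
\section{Proof of the duality}\label{sec:proof}
%%%%%%%%%%%%%%%%%%%

\subsection{Computation of the endomorphism ring}
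For $\lambda\le_r\nu$, put
\[\cL_{\nu,\tau}=\IC(X^\reg_\nu,\Q)\star\mathbb S_{\tau_1}(\cD_1)\star\mathbb S_{\tau_2}(\cD_2)\star\cdots,\]
where Schur functors are formed using $\star$. Let $\rho$ have $|\tau_k|$ parts equal to $k$. Since sum maps are finite, $\cL_{\nu,\tau}$ is the intersection complex of the leaf $(\nu,\rho)$ with coefficients in the irreducible representation $\boxtimes_k\tau_k$ of $\prod_k\fS_{|\tau_k|}$. These sheaves are absolutely simple and pairwise non-isomorphic.

\begin{theorem}\label{thm:end}
There is an isomorphism $\cT_\Q\cong\bigoplus U_{\nu,\tau}\otimes\cL_{\nu,\tau}$ which $\Phi$ takes to \eqref{eq:bimodule}. The functor $\Phi$ identifies $\End(\cT_\Z)$ with $R^!$.
\end{theorem}

\begin{proof}
We work over $\Q$ and regard $\cS=(\cS_v)$ and $\cH=(\cH_m)$ as graded objects. Let $\cS^\circ\subset\cS$ and $\cH^\circ\subset\cH$ be the common kernels of the $b_k^*$. For $\nu\ge\lambda$, let $\cI_\nu\subset\cS^\circ_{\nu'-\lambda'}$ be the common kernel of the $e_i$. Monomials in the $f_i$ and $b_k$ give maps
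\begin{equation}\label{eq:decomp}
\bigoplus_\nu V_\nu\otimes\cI_\nu\star\Sym\Big(\bigoplus_k\cD_k\Big)\to\cS,\qquad\cH^\circ\star\Sym\Big(\bigoplus_k\cD_k\Big)\to\cH.
\end{equation}
By Proposition~\ref{prop:morphisms}, on each hyperbolic stalk they induce the isomorphisms \eqref{eq:frenkel} and \eqref{eq:vacuum}. By Proposition~\ref{prop:exact}(1), they are therefore well defined and are isomorphisms. Moreover $\Phi_x(\cI_\nu)$ is the appropriate graded piece of $V_\nu^!\otimes(\Lambda_{1,r}^\circ)^{\otimes b}$. Since $\Lambda^\circ_{1,1}=\Q$, the sheaf $\cH^\circ_m$ is the skyscraper at the origin with stalk $\Lambda^\circ_{n,1}[m]$.

We claim that $\cI_\nu=\IC(X_\nu^\reg,\Q)$ if $\lambda\le_r\nu$, and that $\cI_\nu=0$ otherwise. By \eqref{eq:decomp}, $\cI_\nu$ is the quotient of the semisimple sheaf $\cS_{\nu'-\lambda'}$ by the images of all $f_i$ and $b_k$. These images vanish on the simple locus. Take a point $x$ outside that locus. In the chart at $x$, the constituents attached to the leaf of $x$ form the external product of the summands on the smallest leaves of the factors of \eqref{eq:chart}. At least one factor has nonzero dimension vector. For a Jordan factor of dimension $k>0$, this summand is a single copy of $\cD_k$, because the punctual Quot scheme is irreducible of dimension $rk-1$ \cite{Bar,EL}. It is then the image of $b_k$ applied to $\cS_0$. For a cyclic factor with $n\ge2$ and $u\ne0$, the summand is the top homology of the central fiber. It is spanned by the images of the $f_i$, since these homology groups form an irreducible highest weight module \cite[Theorem 10.2]{N98}. This proves the claim.

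Now substitute \eqref{eq:decomp} into $\cT_{\kappa,\rho}$, and apply the Cauchy formula to $\Sym(\Q^{a+1}\otimes\cD_k)$. We get $\cT_{\kappa,\rho}\cong\bigoplus U_{\nu,\tau}(\kappa,\rho)\otimes\cL_{\nu,\tau}$. The hyperbolic stalk at $x_{\eta,\sigma}$ replaces $\cD_k$ by the space $\Q^{b+1}$ with basis $\xi_{k,j}$. By Proposition~\ref{prop:morphisms}(2), the $(i,j)$ basis vector of $\Q^{a+1}\otimes\Q^{b+1}$ acts as $B_k$ on the $(i,j)$ entry of the array in Section~\ref{sec:bimodule}. So we recover \eqref{eq:bimodule}, with $\Phi(\cL_{\nu,\tau})=U^!_{\nu,\tau}$.

It follows that $\End(\cT_\Z)$ is a subring of $R^!$ with the same rational span. By \eqref{eq:basechange}, \eqref{eq:PhiT} and faithfulness, the map $\End(\cT_\Z)\to\End_\Z(\sF)$ remains injective modulo every prime. Its image is therefore saturated, and so equals $R^!$.
\end{proof}

\subsection{The categories of the strata}
We return to an arbitrary field $\kk$. Fix a stratum $j\colon Z=Z_{\nu,m}\hookrightarrow X$, and put $\Delta=\pH^0j_!$ and $\nabla=\pH^0j_*$. For $\rho\vdash m$, let
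\[\cG_\rho=j^*\cT_{\nu,\rho}=\kk_{X^\reg_\nu}[\dim X_\nu^\reg]\boxtimes\cH_\rho|_{S^m\Sigma^\circ}.\]
Let $\cQ(Z)$ be the category of subquotients of sums of the $\cG_\rho$. Take a chart at a point of $Z$ whose component in $S^m\Sigma^\circ$ is $mp$. There $Z$ becomes $\bV\times\{0\}\times S^m(\C^2)$, so restriction gives an exact functor
\[\res\colon\Perv(Z,\kk)\to\Perv(S^m(\C^2),\kk).\]
It is faithful, since each leaf of $Z$ is connected and meets the chart. It takes the $\cG_\rho$ to the projective-injective generators of \cite{BM22}.

\begin{lemma}\label{lem:stratum}
The functor $\res$ is an equivalence $\cQ(Z)\simeq\Perv(S^m(\C^2),\kk)$.
\end{lemma}

\begin{proof}
A basis of $\Hom(\cG_\rho,\cG_\sigma)$ is given by the top components of the fiber product of $\prod\Hilb^{\rho_i}\Sigma^\circ$ and $\prod\Hilb^{\sigma_j}\Sigma^\circ$ over $S^m\Sigma^\circ$. Punctual Hilbert schemes are irreducible, and configuration spaces of a connected surface are connected. So such a component is determined by the lengths of the subschemes at each point of a generic support. This description is the same for $\Sigma^\circ$ and for a ball. Hence $\res$ is fully faithful on the $\cG_\rho$.

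Let $\cN\subset\cG$, where $\cG$ is a sum of sheaves $\cG_\rho$. Choose another such sum $\cG'$ and a surjection $\res\cG'\to\res\cN$, and lift it to $\cG'\to\cG$. By exactness and faithfulness, the lift has image $\cN$. Thus every object of $\cQ(Z)$ is a quotient of a sum of $\cG_\rho$. It follows that $\Hom(\cG_\rho,-)=\Hom(\res\cG_\rho,\res(-))$ on $\cQ(Z)$. So the $\cG_\rho$ are projective generators, and $\res$ is an equivalence.
\end{proof}

\begin{lemma}\label{lem:nabla}
\begin{enumerate}
\item The map $\Delta\cG_\rho\to\cT_{\nu,\rho}$ is injective, and $\cT_{\nu,\rho}\to\nabla\cG_\rho$ is surjective. The dimension of $\Phi\Delta\cG_\rho$ is independent of $\kk$.
\item On $\cQ(Z)$, the functor $\Phi\nabla$ is represented by a sum $\cG_Z$ of sheaves $\cG_\sigma$, with multiplicities independent of $\kk$. In particular $\nabla$ and $\Delta$ are exact on $\cQ(Z)$.
\end{enumerate}
\end{lemma}

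\begin{proof}
The stratum $Z$ is open in the support of $\cT_{\nu,\rho}$. So Proposition~\ref{prop:exact}(2) shows that $\Phi\cT_{\nu,\rho}\to\Phi\nabla\cG_\rho$ is the projection onto the span of a set of components, and this set is independent of $\kk$. Together with duality this proves (1).

By Lemma~\ref{lem:stratum} and its proof, objects of $\cQ(Z)$ have the form $\kk[\dim X_\nu^\reg]\boxtimes\cN$. The functor $\Phi_x\nabla$ takes $H^0$ of the $!$-restriction to $X_x^+\cap Z$. This set is a disjoint union, over the preimages $(x_1,x_2)$ of $x$ under the sum map, of open and closed pieces
\[(X^+_{x_1}\cap X_\nu^\reg)\times S^{m_0}C_0\times S^{m_1}C_1\times\dots\times S^{m_b}C_b.\]
Here $C_1,\dots,C_b$ are discs through $p_1,\dots,p_b$, and $C_0\subset\Sigma^\circ$ is a disc centered at the origin, punctured if $n\ge2$. By the K\"unneth formula in the lowest degree, such a piece contributes a sum of copies of
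\[\Psi(\cN)=H^0\Big(\prod_jS^{m_j}C_j,\ g^!\cN\Big).\]
There is one copy for each half-dimensional component of the first factor.

Replacing $C_0$ by a small disc inside it gives a functor $\Psi'$ and a restriction map $\Psi\to\Psi'$. On $\cH_\rho$ both functors are spanned by Lagrangian components. These components correspond bijectively because $C_0$ is connected. Both functors are left exact, and the $\cG_\rho$ are injective cogenerators, so $\Psi\cong\Psi'$. An isotopy of $\Sigma^\circ$ moves all the discs into the ball used to define $\res$. This identifies $\Psi'$ with $\res$ followed by the hyperbolic stalk functor of \cite{BM22} for the composition $(m_0,\dots,m_b)$. By \cite[Theorem 4.7]{BM22}, it is represented by $\cG_{(m_0,\dots,m_b)}$. Thus $\nabla$ is exact, and so is $\Delta$ by duality.
\end{proof}

\begin{lemma}\label{lem:costalk}
The object $\res(\pH^0j^!\cT)$ is injective.
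\end{lemma}

\begin{proof}
By duality it suffices to show that $\res(\pH^0j^*\cT)$ is projective. In the chart, $\cT$ is a sum of external products of three terms: a constant sheaf on $\bV$, a perverse sheaf on the cyclic factor, and a sheaf $\cS_c\star\cH_\sigma$ on the Jordan factor. So it is enough to show, for $n=1$, that $\pH^0(\cS_c|_{S^c(\C^2)})\cong\cH_c$.

The preimage of $S^c(\C^2)$ in $M_1(c,r)$ is the scheme of length $c$ quotients of $\mathcal O^r$. The open subset where the first copy of $\mathcal O$ surjects is a vector bundle of rank $(r-1)c$ over $\Hilb^c(\C^2)$. The $!$-pushforward of $\kk[2rc]$ from it is $\cH_c$. Over a cycle with $\ell$ distinct points, the fiber of the Quot scheme is irreducible of dimension $rc-\ell$, and it meets this open subset. The complement thus has fibers of dimension at most $rc-\ell-1$. Its contribution lies in ${}^p\!D^{\le-2}$ and does not affect $\pH^0$.
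\end{proof}

\subsection{Finishing the proof}
List the strata as $Z_1,\dots,Z_N$ in any way compatible with their order, so that $X_i=Z_1\cup\dots\cup Z_i$ is closed. Write $j_i,\Delta_i,\nabla_i$ for the inclusion and functors of $Z_i$. If $Z_i=Z_{\nu,m}$, put $\cT^{(i)}=\bigoplus_{\rho\vdash m}\cT_{\nu,\rho}$.

We use the terminology of \cite{BS}. Here \emph{fully stratified} means that the subquotients of $\cP(X,\kk)$ for the filtration by support are the categories $\cQ(Z_i)$, that $\Delta_i$ and $\nabla_i$ are exact, and that the support filtration of a projective has sections $\Delta_i(\text{projective})$, and dually for injectives. A \emph{tilting generator} has one filtration by objects $\Delta_i(\text{projective})$ and another by objects $\nabla_i(\text{injective})$. For each $i$ it must also have a summand supported on $X_i$ that restricts to a projective generator of $\cQ(Z_i)$.

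\begin{proof}[Proof of Theorem~\ref{thm:main}]
The assertion about $\End(\cT)$ follows from Theorem~\ref{thm:end} and \eqref{eq:basechange}. Let $A\subset\End(\sF\otimes\kk)$ be the algebra of operators that preserve $\Phi(\cN)$ for every subobject $\cN$ of every $\cT^{\oplus a}$. Since $\Phi$ is exact and faithful, it is an equivalence $\cP(X,\kk)\simeq A\md$ \cite[Lemma 2.13]{DM}.

\emph{Step 1: $A\subset R\otimes\kk$.} Let $P_\Z\subset\cT_\Z\otimes\sF^*$ be the common kernel of the maps $\phi\otimes1-1\otimes\Phi(\phi)^*$, where $\phi$ runs over a basis of $\End(\cT_\Z)$. Then $\Phi(P_\Z)$ is the centralizer of $R^!$ in $\End_\Z(\sF)$, which is $R$. As $R$ is saturated, Proposition~\ref{prop:exact}(1) shows that $P_\Z\otimes^L\kk$ is a perverse subsheaf of $\cT_\kk\otimes\sF^*$. Its image $R\otimes\kk$ under $\Phi$ is stable under $A$ and contains the identity. Hence it contains $A$.

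\emph{Step 2: a lower bound for $\dim A$.} Let $\cP_i$ be the category of subquotients of sums of $\cT^{(1)},\dots,\cT^{(i)}$. It is the module category of a quotient $A_i$ of $A$. Let $P_i\in\cP_i$ be the regular module, which represents $\Phi$, and put $P_0=0$. There are surjections $P_i\to P_{i-1}$.

The functor $j_i^*$ takes $\cP_i$ to $\cQ(Z_i)$. By Lemma~\ref{lem:nabla}, its adjoints $\Delta_i$ and $\nabla_i$ take $\cQ(Z_i)$ to $\cP_i$. So $j_i^*P_i$ represents $\Phi\nabla_i$, which means that $j_i^*P_i\cong\cG_{Z_i}$. Write $\cG_{Z_i}=j_i^*\cT'$, where $\cT'$ is a sum of sheaves $\cT_{\nu,\sigma}$. As $P_i$ is projective in $\cP_i$, the map $P_i\to\nabla_i\cG_{Z_i}$ lifts along the surjection $\cT'\to\nabla_i\cG_{Z_i}$. The composite $\Delta_i\cG_{Z_i}\to P_i\to\cT'$ is the canonical map, which is injective. We obtain a complex
\begin{equation}\label{eq:ses}
0\to\Delta_i\cG_{Z_i}\to P_i\to P_{i-1}\to0
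\end{equation}
that is exact except possibly in the middle. Therefore
\[\dim A\ge\dim A_N\ge\sum_id_i,\qquad d_i=\dim\Phi\Delta_i\cG_{Z_i}.\]

\emph{Step 3: $\sum d_i=\rk R$.} By Lemma~\ref{lem:nabla} the $d_i$ are independent of $\kk$, so we may compute them over $\Q$. Each $\cL_{\nu,\tau}$ is a summand of some $\cT_{\nu,\rho}$ with $|\rho|=|\tau|$, because $\cD_k$ is a summand of $\cH_k$. Thus for $Z_i=Z_{\nu,m}$ the category $\cQ(Z_i)$ is semisimple, and its simple objects are the $j_i^*\cL_{\nu,\tau}$ with $|\tau|=m$. Both $\Delta_i$ and $\nabla_i$ take values in a semisimple category, so both equal the intermediate extension. Hence $d_i=\sum_{|\tau|=m}(\dim\Phi\cL_{\nu,\tau})^2$. By Theorem~\ref{thm:end}, the sum of these numbers is $\rk R$.

Steps 1--3 show that $A=A_N=R\otimes\kk$, which proves (1). They also show that every complex \eqref{eq:ses} is exact.

\emph{Step 4: the stratification.} By \eqref{eq:ses}, any map from $P_i$ to an object supported on $X_{i-1}$ factors through $P_{i-1}$. By descending induction, $\cP_i$ is therefore the category of all objects of $\cP(X,\kk)$ supported on $X_i$. The functor $j_i^*$ has a fully faithful adjoint, so it identifies $\cP_i/\cP_{i-1}$ with $\cQ(Z_i)$. This is $HS_\kk(m,m)\md$, by Lemma~\ref{lem:stratum} and \cite{BM22}. Together with \eqref{eq:ses}, Lemma~\ref{lem:nabla} and Verdier duality, this shows that $\cP(X,\kk)$ is fully stratified.

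Let $\cT_{\le i}$ be the largest subobject of $\cT$ supported on $X_i$. Proposition~\ref{prop:exact}(2) shows that
\[0\to\cT_{\le i-1}\to\cT_{\le i}\to\nabla_i(\pH^0j_i^!\cT)\to0\]
is exact. Since $\cT_{\le i}\in\cP_i$, the object $\pH^0j_i^!\cT=j_i^*\cT_{\le i}$ lies in $\cQ(Z_i)$. It is injective there by Lemma~\ref{lem:costalk}. So $\cT$ has a costandard filtration, and by self-duality it has a standard one. It contains every $\cT^{(i)}$, so it is a tilting generator. This proves (2).

\emph{Step 5: Ringel duality.} Transposition of cycles is an anti-involution of $\End(\cT)=R^!\otimes\kk$, and we use it to identify left and right modules. Applying (1) to $X^!$ gives
\[\End(\cT)\md\simeq\cP(X^!,\kk).\]
Under this equivalence, the projection onto $\cT_{\nu,\rho}$ computes the hyperbolic stalk at the point of $X^!$ labeled by $((\nu+m)^t,\rho)$, where $m=|\rho|$. As $\rho$ varies, these points meet each leaf of the stratum matched with $Z_{\nu,m}$ by \eqref{eq:dualstrata}. So the modules killed by the projections onto $\cT^{(1)},\dots,\cT^{(i)}$ are the sheaves that vanish on the duals of $Z_1,\dots,Z_i$. In other words, the equivalence carries the Ringel dual stratification to the stratification of $\cP(X^!,\kk)$.

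In a stratified category the objects $\Delta_i(\text{projective})$ have finite projective dimension, generate the perfect complexes, and have no higher extensions into costandard objects. By induction on $i$, $\cT$ generates the same thick subcategory. Hence $\cT$ is a tilting module in the sense of \cite{Hap}, and $R\Hom(\cT,-)$ is a derived equivalence. It takes $\cT$ to $R^!\otimes\kk$, and it takes the injective module $A^*$ to $\sF^*\otimes\kk$. The intersection form on $\sF$ is unimodular, and transposition is the adjoint for it. So $\sF^*\otimes\kk\cong\sF\otimes\kk=\Phi(\cT^!)$ as $R^!$-modules. This proves (3).
\end{proof}

%%%%%%%%%%%%%%%%%%%
\section{Integral forms, Uhlenbeck spaces and intersection cohomology}\label{sec:apps}
%%%%%%%%%%%%%%%%%%%

\begin{proposition}\label{prop:intrinsic}
Consider torsion-free perverse sheaves $\cN$ on $X$ over $\Z$ such that $\cN\otimes\Q$ is a direct sum of intersection complexes of leaves, with monodromy factoring through the groups $\prod_k\fS_{m_k}$. Then $\cP(X,\kk)$ is the category of subquotients of the sheaves $\cN\otimes\kk$.
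\end{proposition}

\begin{proof}
The sheaves $\cT_\Z^{\oplus a}$ are of this kind, which gives one inclusion. For the other, note that a subobject $P'\subset P_\Z$ with $1\in\Phi(P')$ is all of $P_\Z$. Indeed, for each prime $p$ the image of $\Phi(P')$ in $R\otimes\mathbb F_p$ is a submodule containing $1$, by Theorem~\ref{thm:main}(1).

All the intersection complexes in question occur in $\cT_\Q$. Clearing denominators therefore embeds $\cN$ in some $\cT_\Z^{\oplus a}$. An element $\phi\in\Phi(\cN)\subset\sF^{\oplus a}$ defines a map $P_\Z\subset\cT_\Z\otimes\sF^*\to\cT_\Z^{\oplus a}$ sending $1$ to $\phi$. By the previous paragraph, applied to the preimage of $\cN$, this map lands in $\cN$. Hence $\cN$ is a quotient of a sum of copies of $P_\Z$, and $\cN\otimes\kk\in\cP(X,\kk)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:uhl}]
A Gieseker space is simply connected, as it retracts onto a connected projective variety with an affine paving. In it, the preimage of a leaf $(\nu,\rho)$ has codimension $r|\rho|-\ell(\rho)$, which is at least $2$ when $\rho\neq\varnothing$. So every $X_\nu^\reg$ is simply connected. By \cite[Lemma 3.4]{BM22} and Lemma~\ref{lem:stratum}, $\cQ(Z_i)=\Perv(Z_i,\kk)$ for all $i$.

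Now compute extensions in $\Perv(X,\kk)$. For $\cN\in\cQ(Z_l)$, the group $\Ext^1(\Delta_i\cG_\rho,\nabla_l\cN)$ embeds in $\Hom(j_{i!}\cG_\rho,j_{l*}\cN[1])$. The latter vanishes by adjunction if $i\ne l$, and by projectivity of $\cG_\rho$ if $i=l$. So \eqref{eq:ses} gives $\Ext^1(P_N,\nabla_l\cN)=0$.

Every simple object $\cL$ of $\Perv(X,\kk)$ embeds in some $\nabla_l\cN$, which lies in $\cP(X,\kk)$. Since $P_N$ is projective in $\cP(X,\kk)$, the map from $\Hom(P_N,\nabla_l\cN)$ to $\Hom(P_N,\nabla_l\cN/\cL)$ is onto. Hence $\Ext^1(P_N,\cL)=0$. Thus $P_N$ is projective in $\Perv(X,\kk)$ and surjects onto every simple object. Every object is then a quotient of a sum of copies of $P_N$, and so lies in $\cP(X,\kk)$. The last assertion follows from Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:satake}]
Let $x$ be the cone point, so that $\Phi_x(\cS_v)=F:=\cF[\mu',\lambda'']$ over $\Z$. Let $\Delta$ and $\nabla$ be the perverse $!$- and $*$-extensions of the shifted constant sheaf on $X^\reg_\mu$. Then $\IC(X,\kk)$ is the image of $\Delta\to\cS_v\to\nabla$. The hyperbolic stalks of these three sheaves are free on sets of components, so they commute with change of coefficients. Over every field the first map is injective and the second is surjective, by Lemma~\ref{lem:nabla}.

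Put $F_0=F\cap V^!_\mu$. The proof of Theorem~\ref{thm:end} shows that over $\Q$ the image of the first map is $F_0\otimes\Q$. It also shows that the kernel of the second map is spanned by the images of the $f_i$ and $B_k$, so it is the orthogonal complement of $F_0$. Hence over $\Z$ we have $\Phi_x\Delta=F_0$ and $\Phi_x\nabla=F/F_0^\perp=F_0^*$. So $\dim\Phi_x\IC(X,\kk)$ is the rank over $\kk$ of the form on $F_0$, which is the contravariant form of $V_\mu^!$.

The canonical basis of $V_\mu^!$ is a $\Z$-basis of the lattice generated from the highest vector by the Kostant form. It is also part of a basis of the Fock space that is unitriangular with respect to configurations \cite[\S4]{Ugl}. That lattice is therefore saturated in $\cF$, and $F_0$ is one of its weight spaces. Finally, $L_\kk(w^!)$ is obtained by tensoring that lattice with $\kk$ and dividing by the radical of the contravariant form.
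\end{proof}

\begin{thebibliography}{BLPW16}

\bibitem[AM15]{AM} P.~N. Achar and C. Mautner, \emph{Sheaves on nilpotent cones, Fourier transform, and a geometric Ringel duality}, Mosc. Math. J. \textbf{15} (2015), 407--423.

\bibitem[Bar00]{Bar} V. Baranovsky, \emph{Moduli of sheaves on surfaces and action of the oscillator algebra}, J. Differential Geom. \textbf{55} (2000), 193--227.

\bibitem[BF10]{BF} A. Braverman and M. Finkelberg, \emph{Pursuing the double affine Grassmannian I}, Duke Math. J. \textbf{152} (2010), 175--206.

\bibitem[BLPW16]{BLPW} T. Braden, A. Licata, N. Proudfoot and B. Webster, \emph{Quantizations of conical symplectic resolutions II: category $\mathcal O$ and symplectic duality}, Ast\'erisque \textbf{384} (2016), 75--179.

\bibitem[BM19]{BM19} T. Braden and C. Mautner, \emph{Ringel duality for perverse sheaves on hypertoric varieties}, Adv. Math. \textbf{344} (2019), 35--98.

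\bibitem[BM22]{BM22} T. Braden and C. Mautner, \emph{Perverse sheaves on symmetric products of the plane}, arXiv:2208.14351.

\bibitem[Bra03]{Bra} T. Braden, \emph{Hyperbolic localization of intersection cohomology}, Transform. Groups \textbf{8} (2003), 209--216.

\bibitem[BS18]{BS} J. Brundan and C. Stroppel, \emph{Semi-infinite highest weight categories}, arXiv:1808.08022.

\bibitem[CB01]{CB1} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. \textbf{126} (2001), 257--293.

\bibitem[CB03]{CB2} W. Crawley-Boevey, \emph{Normality of Marsden--Weinstein reductions for representations of quivers}, Math. Ann. \textbf{325} (2003), 55--79.

\bibitem[CG97]{CG} N. Chriss and V. Ginzburg, \emph{Representation theory and complex geometry}, Birkh\"auser, 1997.

\bibitem[DM82]{DM} P. Deligne and J.~S. Milne, \emph{Tannakian categories}, Lecture Notes in Math. \textbf{900}, Springer, 1982, 101--228.

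\bibitem[Don93]{Don} S. Donkin, \emph{On tilting modules for algebraic groups}, Math. Z. \textbf{212} (1993), 39--60.

\bibitem[EL99]{EL} G. Ellingsrud and M. Lehn, \emph{Irreducibility of the punctual quotient scheme of a surface}, Ark. Mat. \textbf{37} (1999), 245--254.

\bibitem[Fre82]{Fre} I.~B. Frenkel, \emph{Representations of affine Lie algebras, Hecke modular forms and Korteweg--de Vries type equations}, Lecture Notes in Math. \textbf{933}, Springer, 1982, 71--110.

\bibitem[Hap88]{Hap} D. Happel, \emph{Triangulated categories in the representation theory of finite-dimensional algebras}, Cambridge Univ. Press, 1988.

\bibitem[Kac90]{Kac} V.~G. Kac, \emph{Infinite-dimensional Lie algebras}, third ed., Cambridge Univ. Press, 1990.

\bibitem[LR26]{LR} J. Lyu and R. Rim\'anyi, \emph{Goresky--MacPherson duality for bow varieties of affine type A}, arXiv:2611.37714.

\bibitem[LS08]{LS} A. Licata and A. Savage, \emph{Vertex operators and the geometry of moduli spaces of framed torsion-free sheaves}, arXiv:0809.4010.

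\bibitem[Mau14]{Mau} C. Mautner, \emph{A geometric Schur functor}, Selecta Math. (N.S.) \textbf{20} (2014), 961--977.

\bibitem[MO19]{MO} D. Maulik and A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque \textbf{408} (2019).

\bibitem[MV07]{MV} I. Mirkovi\'c and K. Vilonen, \emph{Geometric Langlands duality and representations of algebraic groups over commutative rings}, Ann. of Math. \textbf{166} (2007), 95--143.

\bibitem[Nak98]{N98} H. Nakajima, \emph{Quiver varieties and Kac--Moody algebras}, Duke Math. J. \textbf{91} (1998), 515--560.

\bibitem[Nak01]{N01} H. Nakajima, \emph{Quiver varieties and finite-dimensional representations of quantum affine algebras}, J. Amer. Math. Soc. \textbf{14} (2001), 145--238.

\bibitem[Nak09]{N09} H. Nakajima, \emph{Quiver varieties and branching}, SIGMA \textbf{5} (2009), 003.

\bibitem[Nak17]{N17} H. Nakajima, \emph{Lectures on perverse sheaves on instanton moduli spaces}, IAS/Park City Math. Ser. \textbf{24}, Amer. Math. Soc., 2017.

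\bibitem[Nak18]{N18} H. Nakajima, \emph{Towards geometric Satake correspondence for Kac--Moody algebras: Cherkis bow varieties and affine Lie algebras of type $A$}, arXiv:1810.04293.

\bibitem[NT16]{NT} H. Nakajima and Y. Takayama, \emph{Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$}, arXiv:1606.02002.

\bibitem[SV13]{SV} O. Schiffmann and E. Vasserot, \emph{Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$}, Publ. Math. IH\'ES \textbf{118} (2013), 213--342.

\bibitem[SVV11]{SVV} P. Shan, M. Varagnolo and E. Vasserot, \emph{Koszul duality of affine Kac--Moody algebras and cyclotomic rational DAHA}, arXiv:1107.0146.

\bibitem[Ugl00]{Ugl} D. Uglov, \emph{Canonical bases of higher-level $q$-deformed Fock spaces and Kazhdan--Lusztig polynomials}, Progr. Math. \textbf{191}, Birkh\"auser, 2000, 249--299.

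\bibitem[Vas01]{Vas} E. Vasserot, \emph{Sur l'anneau de cohomologie du sch\'ema de Hilbert de $\mathbf C^2$}, C. R. Acad. Sci. Paris S\'er. I Math. \textbf{332} (2001), 7--12.

\end{thebibliography}

\end{document}
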